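\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjec}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Linear equations in a multiplicative group]{The Growth Rate for Linear Equations in a Multiplicative Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

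\begin{abstract}
Let $\Gamma$ be a multiplicative group of rank $d$ in a field of characteristic zero. We prove that the equation $a_1x_1+\dots+a_nx_n=1$ has at most
\[
\exp\bigl(O(nd\log n)+n^{O(1)}\bigr)
\]
nondegenerate solutions in $\Gamma^n$. The coefficient $n\log n$ of the rank is optimal up to a constant factor, by a construction of Bloom, Sawin, Schildkraut, and Zhelezov. The best previous coefficient, due to Amoroso and Viada, was of order $n^5\log n$. We also prove the bound $n^{O(n(n+r))}$ for solutions in an arbitrary subgroup of rank $r$ of the $n$-dimensional torus. The main proof estimates the Shannon entropy of a random solution. Heights control the places of a number field only on average, and we overcome this with the dyadic layering that Li used to prove the entropic sum-product phenomenon.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be a field of characteristic zero, let $n\ge2$, and let $a_1,\dots,a_n\in K^\times$. A solution of
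\begin{equation}\label{eq:unit}
a_1x_1+\dots+a_nx_n=1
\end{equation}
is \emph{nondegenerate} if no nonempty subsum of the left-hand side vanishes. The \emph{rank} of an abelian group $G$ is $\dim_\Q(G\otimes\Q)$. In 2002, Evertse, Schlickewei, and Schmidt \cite{ESS} showed that a subgroup of $(K^\times)^n$ of rank $r$ contains at most $\exp((6n)^{3n}(r+1))$ nondegenerate solutions, whatever the field and the coefficients. In 2009, Amoroso and Viada improved the dependence on $n$, and to our knowledge their bound has remained the best one.

\begin{theorem}[{\cite[Theorem 6.2]{AV}}]\label{thm:AV}
A subgroup of $(K^\times)^n$ of rank $r$ contains at most $(8n)^{4n^4(n+r+1)}$ nondegenerate solutions of \eqref{eq:unit}.
\end{theorem}

The central case, which includes the $S$-unit equation, is that of a group $\Gamma^n$ with $\Gamma\le K^\times$. Let $\cN(n,d)$ be the largest possible number of nondegenerate solutions of \eqref{eq:unit} in $\Gamma^n$, over all $K$, all coefficients, and all $\Gamma$ of rank at most $d$. Define the growth rate
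\[
\gamma(n)=\limsup_{d\to\infty}\frac{\log\cN(n,d)}{d}.
\]
Throughout, $\log$ is the natural logarithm. Theorem~\ref{thm:AV} with $r=nd$ gives $\gamma(n)=O(n^5\log n)$. For a long time the known lower bounds, going back to Erd\H os, Stewart, and Tijdeman \cite{EST}, were subexponential in $d$. This changed in 2026, when Bloom, Sawin, Schildkraut, and Zhelezov disproved the sum-product conjecture over $\R$ and obtained the following from the same number fields.

\begin{theorem}[{\cite[Section 6]{BSSZ}}]\label{thm:BSSZ}
There is an absolute constant $c>0$ such that, for every sufficiently large $n$, one has $\cN(n,d)\ge\exp(cnd\log n)$ for infinitely many $d$.
\end{theorem}

This left the order of $\gamma(n)$ somewhere between $n\log n$ and $n^5\log n$. Our main theorem determines it.

\begin{theorem}[Optimal growth rate]\label{thm:main}
There is an absolute constant $C$ such that, for all $n\ge2$ and $d\ge0$,
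\[
\cN(n,d)\le\exp\bigl(Cnd\log n+n^C\bigr).
\]
Consequently $\gamma(n)=\Theta(n\log n)$ as $n\to\infty$.
\end{theorem}

We make no claim that the term $n^C$ is sharp, and our value of $C$ is large. A shorter argument gives a bound that is better when the rank is small. It applies to all subgroups and removes three powers of $n$ from the exponent in Theorem~\ref{thm:AV}.

\begin{theorem}[Arbitrary subgroups]\label{thm:general}
There is an absolute constant $C$ such that a subgroup of $(K^\times)^n$ of rank $r$ contains at most $n^{Cn(n+r)}$ nondegenerate solutions of \eqref{eq:unit}.
\end{theorem}

Along the way we show that \eqref{eq:unit} has at most $(n+1)^{10(n-1)}$ nondegenerate solutions in roots of unity (Corollary~\ref{cor:roots}). This improves the bound $(n+1)^{3(n+1)^2}$ of Evertse \cite{Ev} and is optimal apart from the constant 10.

The main technical step is the following statement about an arbitrary probability distribution on solutions. It has no nondegeneracy hypothesis.

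\begin{theorem}[Concentration on a subspace]\label{thm:subspace}
There is an absolute constant $C$ with the following property. Let $K$ be a number field, let $N\ge3$, and let $\Gamma\le K^\times$ have rank at most $d$. Let $X$ be a finitely supported random vector in the hyperplane $\{x\in K^N:\sum_ix_i=0\}$, each coordinate of which takes values in a fixed coset of $\Gamma$. Then some subspace $W$, of codimension $j\ge1$ in this hyperplane, satisfies
\[
\Prob(X\in W)\ge\kappa^{-j},\qquad \kappa=\exp\bigl(Cd\log N+N^C\bigr).
\]
\end{theorem}

\subsection{Proof summary and section overview}
The method of \cite{ESS} sorts the large solutions into thin cones and applies the Subspace Theorem to each cone. There are $N^{O(Nd)}$ cones, and this price buys one new linear relation. Paying it $N$ times gives at best $\exp(O(N^2d\log N))$. Theorem~\ref{thm:subspace} says that a relation can be bought, on average, for only $N^{O(d)}$.

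The reason is as follows. Suppose that the solutions close to $x$, in the sense of heights, span a subspace of codimension $j$. Then all coordinates of $x$ are combinations of $j+1$ of them, with coefficients of small height. We pay $O(d\log N)$ in entropy to locate each of these $j+1$ coordinates. Proposition~\ref{prop:cheap}, the heart of the paper, shows that each other coordinate then costs only $d/N+N^{O(1)}$.

The proof of that proposition needs an $L^2$ bound on the logarithmic absolute values, whereas a height gives only an $L^1$ bound. Li \cite{Li} met a similar obstacle in the entropic sum-product problem, where earlier arguments needed min-entropy and only Shannon entropy was available. Li's remedy is to condition on a dyadic layer, whose index has small entropy because it has small mean. We apply this idea at every place, and add up the costs with the Brascamp--Lieb inequality (Lemma~\ref{lem:layers}).

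Several other ingredients have earlier sources. We use interpolation determinants in the spirit of Bombieri and Pila \cite{BP}, together with an almost invariant space of polynomials in the coefficients, as in the theory of moving targets \cite{RV}. Splitting a measure by observing it through Gaussian noise is the idea behind stochastic localization \cite{El}. Lemma~\ref{lem:phase} is a simple case of the quantitative equidistribution of small points \cite{Bi,FRL}.

Section~\ref{sec:prelim} collects the preliminaries and proves the layering lemma. Section~\ref{sec:small} counts solutions that are very close to each other, and Section~\ref{sec:large} bounds the number of scales at which large solutions occur. Section~\ref{sec:cheap} proves Proposition~\ref{prop:cheap}, from which Section~\ref{sec:subspace} derives Theorem~\ref{thm:subspace}. Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:general}, and Section~\ref{sec:open} lists some remaining questions.

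\section{Preliminaries}\label{sec:prelim}

All implied constants are absolute. We write $[N]=\{1,\dots,N\}$. Products and quotients of vectors are taken coordinatewise.

\subsection{Entropy}
We write $H$ for Shannon entropy, $I$ for mutual information, and $\Ent$ for differential entropy. Besides the chain rule, we use three standard facts \cite{CT}.
\begin{enumerate}
\item[(E1)] If $J$ takes nonnegative integer values and has mean $\mu$, then
\[
H(J)\le\log(1+\mu)+\mu\log(1+1/\mu)\le\min\{\log(1+\mu)+1,\ 2\sqrt\mu\}.
\]
\item[(E2)] If $\chi$ is a standard Gaussian independent of $\zeta$, then $I(\zeta;\zeta+t\chi)\le\frac12\log(1+\E\zeta^2/t^2)$.
\item[(E3)] If an event has probability $q$ under the joint law of $(Z,Y)$ and at most $p$ under the product of the marginals, then $I(Z;Y)\ge q\log(1/p)-\log2$.
\end{enumerate}
We also need the entropy form of the geometric Brascamp--Lieb inequality.

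\begin{theorem}[see \cite{CC}]\label{thm:BL}
Let finitely many unit vectors $\theta_v\in\R^e$ and weights $c_v>0$ satisfy $\sum_vc_v\theta_v\theta_v^{T}=\mathrm{Id}$. If $Y$ has a bounded density on $\R^e$ and a finite second moment, then $\Ent(Y)\le\sum_vc_v\Ent(\langle\theta_v,Y\rangle)$.
\end{theorem}

\subsection{Heights and profiles}
Until Section~\ref{sec:main}, $K$ is a number field unless stated otherwise. For a place $v$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value on $\Q$, and let $w_v=[K_v:\Q_v]/[K:\Q]$. Put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise. We write $\int f=\sum_vw_vf(v)$, and $\int_\infty f$ for the same sum over the archimedean places, whose total weight is 1.

A \emph{profile} is a finitely supported function $f$ from the places to $\R^k$ with $\int f=0$. By the product formula, each $x\in(K^\times)^k$ has a profile $\ell(x)$, given by $\ell(x)(v)=(\log|x_i|_v)_i$. Define
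\[
h(f)=\int\max_if_i,\qquad \norm f=\int\bigl(\max_if_i-\min_if_i\bigr),
\]
and for scalar profiles let $\norm f_1=\int|f|$. For every index $j$,
\begin{equation}\label{eq:norms}
0\le h(f)\le\norm f\le k\,h(f),\qquad \max_i\norm{f_i-f_j}_1\le\norm f\le\sum_i\norm{f_i-f_j}_1.
\end{equation}
We abbreviate $\norm{\ell(x)}$ to $\norm x$, and $\norm{\ell(\alpha)}_1$ to $\norm\alpha_1$ for $\alpha\in K^\times$. Distances and diameters are measured by $\norm{x/x'}$ for vectors and by $\norm{\alpha/\alpha'}_1$ for scalars. A subscript $J$ denotes restriction to the coordinates in $J$.

The projective height $h(x)=\int\log\max_i|x_i|_v$ is defined for every nonzero vector. If an $m\times k$ matrix has independent rows $x^{(1)},\dots,x^{(m)}$, then
\begin{equation}\label{eq:minors}
h(\text{vector of maximal minors})\le\sum_lh(x^{(l)})+\log m!.
\end{equation}
The profiles of a coset of a group of rank $d$ lie in an affine space of dimension at most $d$. We repeatedly use the volume bound: in a seminormed space of dimension $e$, a subset of a ball of radius $\Delta$ is covered by
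\begin{equation}\label{eq:cover}
(1+2\Delta/\delta)^e
\end{equation}
or fewer balls of radius $\delta$ with centers in the subset.

\subsection{Circuits and the Subspace Theorem}
Let $V_k=\{x\in K^k:\sum_ix_i=0\}$. From now on a \emph{solution} is a vector in $V_k\cap(K^\times)^k$. It is \emph{nondegenerate} if no nonempty proper subsum vanishes.

A \emph{circuit} of a subspace $U\subseteq K^k$ is a minimal set $J$ of coordinates that are linearly dependent on $U$. It carries a relation $\sum_{i\in J}a_ix_i=0$ with all $a_i\ne0$, and the map $x\mapsto ax_J$ takes $U$ onto $V_{|J|}$.

\begin{lemma}\label{lem:circuits}
Suppose that $U\subseteq V_k$ contains a nondegenerate solution. Then there are at most $k$ circuits of $U$ that form a connected hypergraph on $[k]$. In particular:
\begin{enumerate}
\item[(a)] for every profile $\phi$, some circuit $J$ has $\norm{\phi_J}\ge\norm\phi/k$;
\item[(b)] if $\dim U\ge2$, then some circuit has at least three elements.
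\end{enumerate}
\end{lemma}

\begin{proof}
Take the fundamental circuits of a coordinate basis. Their relations span all linear relations on $U$, including $\sum_ix_i=0$. If $[k]$ split into two nonempty parts with each of these circuits inside one part, then the subsum over either part would vanish on $U$. So the hypergraph is connected. Hence $\norm\phi\le\sum_J\norm{\phi_J}$, which gives (a). If every circuit had two elements, then all coordinates would be proportional on $U$, which gives (b).
\end{proof}

Our only input from Diophantine approximation is the following special case of the parametric Subspace Theorem of Evertse and Ferretti. The linear forms are the coordinates on $V_k$, so every determinant in their statement is $\pm1$.

\begin{theorem}[{\cite[Theorem 2.1]{EF}}]\label{thm:EF}
Let $k\ge3$ and $0<\delta\le1$. For each place $v$ choose $i(v)\in[k]$ and real numbers $c_{iv}$, $i\ne i(v)$, which vanish for all but finitely many $v$. Suppose that $\sum_ic_{iv}=0$ for each $v$ and that $\sum_v\max_ic_{iv}\le1$. Then $(2^k/\delta)^{O(1)}$ proper subspaces of $V_k$ suffice to cover all nonzero $y\in V_k$ such that
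\[
\prod_v\max_{i\ne i(v)}|y_i|_v^{w_v}Q^{-c_{iv}}\le Q^{-\delta}\qquad\text{for some }Q\ge k^{1/\delta}.
\]
\end{theorem}

As in \cite{ESS}, we apply it to thin cones.

\begin{corollary}\label{cor:cone}
Let $k\ge3$ and let $\phi$ be a profile with $\norm\phi=1$. The solutions $y\in V_k$ such that $\norm{\ell(y)-R\phi}\le R/(2k^2)$ for some $R\ge2k^2\log k$ lie in $2^{O(k)}$ proper subspaces of $V_k$.
\end{corollary}

\begin{proof}
Let $i(v)$ maximize $\phi_i(v)$, let $\bar\phi(v)$ be the mean of the other $k-1$ coordinates, and put $c_{iv}=w_v(\phi_i(v)-\bar\phi(v))$. These satisfy the hypotheses of Theorem~\ref{thm:EF}. By \eqref{eq:norms}, $\int\bar\phi=-h(\phi)/(k-1)\le-k^{-2}$. For $Q=e^R$, the logarithm of the product in that theorem is at most
\[
h(\ell(y)-R\phi)+R\int\bar\phi\le-\frac R{2k^2}.
\]
So the theorem applies with $\delta=1/(2k^2)$.
\end{proof}

\subsection{A layering lemma}
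Let $E$ be a space of scalar profiles of dimension $e\ge1$. In this subsection $v$ ranges over the finitely many places at which $E$ does not vanish identically. By a lemma of Lewis \cite{Le}, there are a Euclidean norm $|\cdot|$ on $E$, unit vectors $\theta_v\in E$, and numbers $\sigma_v>0$ such that
\begin{equation}\label{eq:lewis}
f(v)=\sigma_v\langle\theta_v,f\rangle\quad(f\in E),\qquad \sum_v\mu_v=1,\qquad e\sum_v\mu_v\theta_v\theta_v^T=\mathrm{Id},
\end{equation}
where $\mu_v=w_v\sigma_v$. To see this, let $\xi_v$ be evaluation at $v$, and maximize $\det\Sigma$ over positive semidefinite $\Sigma$ with $\sum_vw_v(\xi_v^T\Sigma\xi_v)^{1/2}\le1$. In coordinates where the maximizer is the identity, the Lagrange condition is \eqref{eq:lewis} with $\sigma_v=|\xi_v|$. Note that
\[
\norm f_1=\sum_v\mu_v|\langle\theta_v,f\rangle|,\qquad \frac{|f|^2}e=\sum_v\mu_v\langle\theta_v,f\rangle^2.
\]
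The next lemma upgrades an $L^1$ bound to an $L^2$ bound, at a cost that is an arbitrarily small multiple of the dimension.

\begin{lemma}\label{lem:layers}
Let $\bZ$ be a finitely supported random element of $E$ with $\E\norm\bZ_1\le1$, and let $\lambda\ge1$. Then some Euclidean ball of radius $2\lambda^2\sqrt e$ contains $\bZ$ with probability at least $\exp(-4e/\lambda-1)$.
\end{lemma}

\begin{proof}
Put $t=\lambda^2$. First let $\zeta$ be a finitely supported real random variable, and let $\alpha=\E|\zeta|/t$. Following \cite[Section 2.3]{Li}, let $J$ be the index of the dyadic layer of $\zeta$: set $J=0$ if $|\zeta|\le t$, and $J=j\ge1$ if $2^{j-1}t<|\zeta|\le2^jt$. Then $J\le|\zeta|/t$, so $H(J)\le2\sqrt\alpha$ by (E1).

Conditionally on $J=j\ge1$, the bound in (E2) is at most $\frac12\log(1+4^j)\le j$. Conditionally on $J=0$, it is at most the conditional mean of $|\zeta|/t$. Therefore
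\[
I(\zeta;\zeta+t\chi)\le H(J)+I(\zeta;\zeta+t\chi\mid J)\le2\sqrt\alpha+\alpha.
\]

Now let $G$ be an independent standard Gaussian in $E$, and put $Y=\bZ+tG$ and $\zeta_v=\langle\theta_v,\bZ\rangle$. By Theorem~\ref{thm:BL} and Jensen's inequality,
\[
I(\bZ;Y)=\Ent(Y)-\Ent(tG)\le e\sum_v\mu_vI(\zeta_v;\zeta_v+t\chi)\le e\Bigl(\frac2{\sqrt t}+\frac1t\Bigr)\le\frac{3e}\lambda.
\]
The event $|\bZ-Y|\le2t\sqrt e$ has probability at least $3/4$. If $p$ is the largest probability that $\bZ$ lies in a ball of that radius, then (E3) gives $\frac34\log(1/p)\le3e/\lambda+\log2$.
\end{proof}

\section{Solutions that are close together}\label{sec:small}

In this section we regard $K$ as embedded in $\mathbb C$ at each archimedean place. The phase $\alpha/|\alpha|$ of $\alpha\in K^\times$ is then a function on these places.

\begin{lemma}\label{lem:phase}
Let $0<\lambda\le1/2$. Let $\alpha$ be a finitely supported random element of $K^\times$ whose support has diameter at most $\lambda^2$ and whose atoms have mass at most $\lambda^2$. Then $\int_\infty\bigl|\E\,\alpha/|\alpha|\bigr|^2\le8\lambda$.
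\end{lemma}

\begin{proof}
Put $\rho=1-\lambda$. For a nonzero complex number $\beta=|\beta|\omega$, let $\tau=\min\{|\beta|,|\beta|^{-1}\}$. Then
\[
\frac{|1-\beta|^2}{\max\{1,|\beta|\}^2}=(1-\tau)^2+\tau|1-\omega|^2,\qquad |1-\rho\omega|^2=\lambda^2+\rho|1-\omega|^2.
\]
The ratio of these quantities is at most $\max\{(1-\tau)^2/\lambda^2,1/\rho\}$. Hence
\[
\log|1-\beta|\le\log^+|\beta|+\log|1-\rho\omega|+\frac{\bigl|\log|\beta|\bigr|}\lambda+\lambda.
\]
Take $\beta=\alpha/\alpha'$, where $\alpha'$ is an independent copy of $\alpha$. At a nonarchimedean place we have $\log|1-\beta|_v\le\log^+|\beta|_v$. If $\beta\ne1$, the product formula for $1-\beta$ therefore gives $\int_\infty\log|1-\rho\omega|\ge-3\lambda$. If $\beta=1$, which has probability at most $\lambda^2$, this integral equals $\log\lambda\ge-1/\lambda$. Taking expectations and expanding the logarithm,
\[
-4\lambda\le\int_\infty\E\log|1-\rho\omega|=-\sum_{m\ge1}\frac{\rho^m}m\int_\infty\bigl|\E(\alpha/|\alpha|)^m\bigr|^2.
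\]
It remains to keep the term $m=1$.
\end{proof}

\begin{proposition}\label{prop:small}
Let $N\ge3$ and $2\le k\le N$. A finite set $F\subset V_k$ of pairwise nonproportional nondegenerate solutions, of diameter at most $N^{-10}$, has at most $N^{10(k-2)}$ elements.
\end{proposition}

\begin{proof}
The case $k=2$ is trivial. Let $k\ge3$ and let $x$ be uniform on $F$. We claim that some ratio $x_i/x_j$ with $i\ne j$ has an atom of mass greater than $N^{-10}$.

Suppose not. Fix $a\in F$ and put $y=x/a$, so that $\sum_ja_jy_j=0$. At an archimedean place, let $\omega_j$ be the phase of $y_j$, and let $o=\log(\max_j|y_j|/\min_j|y_j|)$. Choose $i$ maximizing $|a_i|$; this choice depends on the place but not on $x$. Each number $|y_j|/\max_l|y_l|$ lies in $[1-o,1]$, so
\[
\Bigl|\sum_ja_j\omega_j\overline{\omega_i}\Bigr|\le N|a_i|\,o.
\]
Taking expectations gives $1\le\sum_{j\ne i}|\E\,\omega_j\overline{\omega_i}|+N\,\E o$. Average this over the archimedean places, and apply Lemma~\ref{lem:phase} with $\lambda=N^{-5}$ to each $y_j/y_i$. We obtain
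\[
1\le\binom N2\sqrt{8N^{-5}}+N^{-9}\le\sqrt{2/N}+N^{-9}<1,
\]
a contradiction. This proves the claim.

Restrict to the solutions belonging to this atom, and replace the two coordinates $x_i,x_j$ by their sum, which is a fixed nonzero multiple of $x_j$. We get more than $N^{-10}|F|$ pairwise nonproportional nondegenerate solutions in $V_{k-1}$, and their diameter is no larger than that of $F$. Induction on $k$ finishes the proof.
\end{proof}

\section{Large solutions occupy few scales}\label{sec:large}

A \emph{dyadic interval} is an interval $(2^{m-1},2^m]$ with $m$ an integer. The following bound has to allow approximate solutions, because we will apply it to equations whose coefficients vary.

\begin{proposition}\label{prop:scales}
Let $N\ge3$ and $2\le k\le N$, and let $E$ be a space of $\R^k$-valued profiles of dimension at most $e$. Consider the $f\in E$ with $\norm f\ge N^8$ for which some nondegenerate solution $y\in V_k$ has
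\[
\norm{\ell(y)-f}\le N^{-8}\norm f.
\]
The numbers $\norm f$ lie in at most $\exp(O(e\log N+N^2))$ dyadic intervals.
\end{proposition}

\begin{proof}
Put $\delta=N^{-8}$. By \eqref{eq:cover}, we may assume at the cost of a factor $N^{O(e)}$ that every $f/\norm f$ is within $\delta$ of one profile $\phi$ with $\norm\phi=1$. At the cost of a further factor $O(\log N)$, it suffices to bound the length of a sequence of nondegenerate solutions $y^{(t)}$ with
\[
\norm{\ell(y^{(t)})-R_t\phi}\le2\delta R_t,\qquad R_1\ge N^8,\qquad R_{t+1}\ge N^8R_t.
\]
Let $L(m)$ be the supremum of the lengths of such sequences whose span has dimension at most $m$. Proportional vectors have the same norm, so $L(1)\le1$.

Suppose that a finite such sequence spans a space $U$ of dimension $m\ge2$. Let $t_0$ be least such that its first $t_0$ terms span $U$. Then $t_0\le L(m-1)+1$. By Lemma~\ref{lem:circuits}, $U$ has a circuit $J$ with $\norm{\phi_J}\ge1/N$. Its coefficient vector $a$ consists, up to signs, of the maximal minors of $|J|-1$ of the vectors $y^{(t)}_J$ with $t\le t_0$. So \eqref{eq:norms} and \eqref{eq:minors} give $\norm a\le3N^2R_{t_0}$.

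For $t>t_0$, put $R'=R_t\norm{\phi_J}\ge N^7$. The solution $ay^{(t)}_J\in V_{|J|}$ satisfies
\[
\norm{\ell(ay_J^{(t)})-R_t\phi_J}\le(2+3N^2)\delta R_t\le N^{-3}R'.
\]
If $|J|=2$ this is impossible, since a solution in $V_2$ has norm zero. If $|J|\ge3$, then Corollary~\ref{cor:cone} applies to $\phi_J/\norm{\phi_J}$. It shows that the terms with $t>t_0$ lie in $2^{O(N)}$ proper subspaces of $U$, and each of these contains at most $L(m-1)$ terms. Hence $L(m)\le2^{O(N)}(L(m-1)+1)$, and so $L(k)\le2^{O(N^2)}$.
\end{proof}

\section{Combinations with small coefficients}\label{sec:cheap}

By \eqref{eq:cover}, locating an element of a group of rank $d$ more precisely by a factor $N^2$ costs $O(d\log N)$ in entropy. We now show that the cost is far smaller if the element is a combination of a few fixed numbers with coefficients of small height. Nothing is assumed about the heights of the fixed numbers.

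\begin{proposition}\label{prop:cheap}
There is an absolute constant $C_1\ge1$ with the following property. Let $N\ge3$, $s\le N$, $\Delta\ge N^{C_1}$, and $\xi_1,\dots,\xi_s\in K$. Let $Z$ be a finitely supported random element of a coset of a group $\Gamma\le K^\times$ of rank at most $d$. Suppose that its support has diameter at most $\Delta$, and that every $z$ in the support can be written as
\begin{equation}\label{eq:comb}
z=\sum_{b=1}^su_b(z)\xi_b,\qquad h(1:u_1(z):\dots:u_s(z))\le\rho:=N^{-C_1}\Delta.
\end{equation}
Then the support has a partition into cells of diameter at most $\Delta/N^2$, such that the cell containing $Z$ has entropy at most $d/N+N^{C_1}$.
\end{proposition}

\subsection{Comparing two laws at one place}
Fix the representations \eqref{eq:comb}. For a subset $A$ of the support, let $\rk_D(A)$ be the dimension of the space of functions on $A$ given by polynomials of degree at most $D$ in $u(z)$. Equivalently, it is the dimension of the span of the vectors $m(z)=(u(z)^\alpha)_{|\alpha|\le D}$ with $z\in A$.

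In this subsection we fix a nonempty $A$, a degree $D\ge0$, and $0<\eta\le1/2$. Put $M=\rk_{D+1}(A)$. Call a set $A'\subseteq A$ \emph{thin} if $\rk_D(A')<(1-\eta)M$. For a probability measure $\nu$ on $A$, let $q(\nu)$ be the largest $\nu$-measure of a thin set. The next lemma says that two measures which avoid thin sets give $\log|z|_v$ almost the same distribution.

\begin{lemma}\label{lem:local}
To each probability measure $\nu$ on $A$ one can attach a function $\beta_\nu\ge0$ on the places, depending continuously on $\nu$, with $\int\beta_\nu\le D\rho+2\log(2M)$, such that the following holds. For all $\nu,\nu'$, all places $v$, all $\tau\in\R$, and all $g>0$,
\[
\nu(\log|z|_v\le\tau-g)+\nu'(\log|z|_v\ge\tau+g)\le1+2\eta+q(\nu)+q(\nu')+\frac{2(\beta_\nu(v)+\beta_{\nu'}(v))}g.
\]
\end{lemma}

\begin{proof}
Call $T\subseteq A$ \emph{independent} if the vectors $m(z)$, $z\in T$, are linearly independent. Then $|T|\le M$. For each such $T$, fix a nonsingular square submatrix $\mathsf A_T$ of the matrix with these rows, using all the rows. Put $\lambda_z(v)=\max\{1,\max_b|u_b(z)|_v\}^D$, and define $\beta_T$ by
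\[
M\beta_T(v)=\sum_{z\in T}\log\lambda_z(v)-\log|\det\mathsf A_T|_v+2\epsilon_vM\log(2M).
\]
Expanding the determinant shows that $\beta_T\ge0$. The product formula gives $\int\beta_T\le D\rho+2\log(2M)$.

Fix $v,\tau,g$, and omit $v$ from the notation. Let $S$ and $S'$ be the subsets of $A$ on which $\log|z|\le\tau-g$ and $\log|z|\ge\tau+g$, respectively. Given independent sets $T,T'$, put $P=T\cap S$, $P'=T'\cap S'$, and $p=|P|+|P'|$. We claim that
\begin{equation}\label{eq:det}
p\le M+M(\beta_T+\beta_{T'})/g.
\end{equation}
We may assume that $p>M$. By Laplace expansion, there is a set $\mathcal I$ of $|P|$ monomials such that the submatrix $\mathsf A_P$ of $\mathsf A_T$ with rows $P$ and columns $\mathcal I$ satisfies
\begin{equation}\label{eq:laplace}
|\det\mathsf A_P|\ge\frac{|\det\mathsf A_T|}{(M!)^{\epsilon_v}\prod_{z\in T\setminus P}\lambda_z}.
\end{equation}
Choose $\mathcal I'$ and $\mathsf A_{P'}$ in the same way from $T'$.

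Form the $p\times p$ matrix $\mathsf C$ whose rows are indexed by $z\in P\sqcup P'$ and whose columns are the functions $u(z)^\alpha$ for $\alpha\in\mathcal I$ and $z\,u(z)^\alpha$ for $\alpha\in\mathcal I'$. By \eqref{eq:comb}, each column is a polynomial of degree at most $D+1$ in $u(z)$. Hence $\mathsf C$ has rank at most $M$. Write $\mathsf C=\mathsf C_0+\mathsf C_1$, where $\mathsf C_0$ consists of the blocks $P\times\mathcal I$ and $P'\times\mathcal I'$. Then
\[
|\det\mathsf C_0|=|\det\mathsf A_P|\,|\det\mathsf A_{P'}|\prod_{z\in P'}|z|.
\]
Give a row the weight $\lambda_z$ if $z\in P$, and $\lambda_z|z|e^{-\tau}$ if $z\in P'$. Give a column the weight $1$ if it belongs to $\mathcal I$, and $e^\tau$ if it belongs to $\mathcal I'$. Every entry of $\mathsf C$ is bounded by the product of its two weights, and every entry of $\mathsf C_1$ is bounded by $e^{-g}$ times that product.

Now expand $\det\mathsf C_0=\det(\mathsf C-\mathsf C_1)$ by multilinearity in the rows. A term with more than $M$ rows from $\mathsf C$ vanishes, and every other term has at least $p-M$ rows from $\mathsf C_1$. Therefore
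\[
|\det\mathsf C_0|\le(2^pp!)^{\epsilon_v}e^{-g(p-M)}\prod_{z\in P\sqcup P'}\lambda_z\prod_{z\in P'}|z|.
\]
Since $p\le2M$, we have $2^pp!(M!)^2\le(2M)^{4M}$. Combining the last two displays with \eqref{eq:laplace} and its analog for $P'$ proves \eqref{eq:det}.

Finally, take $M'=\lceil(1-\eta)M\rceil$ independent samples from $\nu$. Discard a sample $z$ if $m(z)$ lies in the span of the vectors of the earlier samples. The set of such $z$ is thin, so each sample is discarded with probability at most $q(\nu)$. The remaining samples form an independent set $T$ with $\E|T\cap S|\ge M'(\nu(S)-q(\nu))$. Put $\beta_\nu=\E\beta_T$, and do the same for $\nu'$. The lemma follows by taking expectations in \eqref{eq:det}, since $M/M'\le1+2\eta\le2$.
\end{proof}

\subsection{Assembling the estimates}
\begin{proof}[Proof of Proposition~\ref{prop:cheap}]
It suffices to find one set of diameter at most $\Delta/N^2$ and probability at least $p=\exp(-d/N-N^{C_1}+1)$. Indeed, the hypotheses survive conditioning, so we can remove such sets one after another. The number of removals before the one containing $Z$ has mean at most $1/p-1$, and hence entropy at most $\log(1/p)+1$ by (E1).

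Let $E$ be the span of $\ell(\Gamma)$ and let $e=\dim E\le d$. We may assume that $e\ge1$, and we equip $E$ with the structure \eqref{eq:lewis}. Set
\begin{gather*}
\varepsilon=2^{-10}N^{-4},\qquad\Lambda=4/\varepsilon,\qquad t=N^a,\qquad\eta=\frac{\varepsilon^3}{3000t},\\
D_0=\lfloor N^2/\eta^2\rfloor+1,\qquad m_0=\frac{N\log(D_0+1)}\eta,\qquad L=\frac d{t^2}+2\log\frac1\eta.
\end{gather*}
We have $m_0<D_0$, because $\log(1+x)\le\sqrt x$. Also $m_0/t^2=O(aN^{13}\log N/t)$. Fix the absolute constant $a$ so large that $t\ge\Lambda$ and $m_0/t^2\le1/(2N)$ for all $N\ge3$. Then
\begin{equation}\label{eq:cost}
m_0L\le\frac d{2N}+N^{O(1)}.
\end{equation}
The constant $C_1$ will be large in terms of $a$.

\emph{Step 1: an $L^2$ bound.} Apply Lemma~\ref{lem:layers} with $\lambda=8N$ to $\ell(Z/z_0)/\Delta$, where $z_0$ is any point of the support. Condition on the resulting ball, which has probability at least $\exp(-d/(2N)-1)$, and choose a new $z_0$ in the new support. With
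\[
\Delta_1=256N^2\Delta,\qquad\bZ=\ell(Z/z_0)/\Delta_1,\qquad\zeta_v=\langle\theta_v,\bZ\rangle,
\]
we now always have $|\bZ|^2\le e$, that is, $\sum_v\mu_v\zeta_v^2\le1$.

\emph{Step 2: making thin sets unlikely.} Start with the current support $A$ and with $D=D_0-1$. If some thin set has conditional probability at least $e^{-L}$, replace $A$ by that set, decrease $D$ by one, and repeat. The number $M=\rk_{D+1}(A)$ starts at no more than $(D_0+1)^N$, stays at least 1, and is multiplied by at most $1-\eta$ at each step. So the process stops after at most $m_0<D_0$ steps, with $D\ge0$.

Condition on the final set $A$, which costs a factor of at most $e^{m_0L}$, and let $\nu$ be the law of $Z$. Then $q(\nu)\le e^{-L}\le\eta$. If $C_1$ is large enough, we also have
\begin{equation}\label{eq:beta}
D\rho+2\log(2M)\le\eta^2\Delta.
\end{equation}

\emph{Step 3: a noisy observation.} Let $Y=\bZ+tG$, with $G$ an independent standard Gaussian in $E$. Let $\nu_Y$ be the conditional law of $Z$ given $Y$, and let $A_Y$ be a thin set attaining $q(\nu_Y)$. Relative to the product of $\nu$ and the law of $tG$, the law of $(Z,Y)$ has density $\exp(\langle Y,\bZ\rangle/t^2-|\bZ|^2/(2t^2))$. The second moment of this density is at most $\exp(d/t^2)$. Since $\nu(A_Y)\le e^{-L}$, the Cauchy--Schwarz inequality gives
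\[
\E\,q(\nu_Y)=\Prob(Z\in A_Y)\le\exp\Bigl(\frac d{2t^2}-\frac L2\Bigr)=\eta.
\]
Apply Lemma~\ref{lem:local} to $\nu$ and $\nu_Y$ with $g=\eta\sigma_v\Delta_1$. After rescaling, it says that for every real $\tau$,
\begin{equation}\label{eq:compare}
\nu_Y(\zeta_v-\eta\ge\tau)\le\nu(\zeta_v+\eta>\tau)+\mathcal E_v,
\end{equation}
where
\[
\mathcal E_v=2\eta+q(\nu)+q(\nu_Y)+\frac{2(\beta_\nu(v)+\beta_{\nu_Y}(v))}{\eta\sigma_v\Delta_1}.
\]
Since $\mu_v/\sigma_v=w_v$, \eqref{eq:beta} gives $\sum_v\mu_v\E\mathcal E_v\le8\eta$.

Let $\psi(x)$ be the point of $[-\Lambda,\Lambda]$ nearest to $x$. Integrating \eqref{eq:compare} over $\tau\in[-\Lambda,\Lambda]$ yields
\[
\E[\psi(\zeta_v)\mid Y]-\E\psi(\zeta_v)\le2\eta+2\Lambda\mathcal E_v.
\]
Multiply by the indicator of $\langle\theta_v,Y\rangle>0$ and take expectations. Given $Z$, this event has probability $\Phi(\zeta_v/t)$, where $\Phi$ is the standard normal distribution function. Thus
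\[
\Cov\bigl(\psi(\zeta_v),\Phi(\zeta_v/t)\bigr)\le2\eta+2\Lambda\E\mathcal E_v.
\]
The function $x\mapsto\Phi(x/t)$ is increasing, with derivative at least $1/(5t)$ on $[-\Lambda,\Lambda]$. Writing the covariance in terms of two independent copies shows that it is at least $\Var\psi(\zeta_v)/(5t)$. Hence
\[
\sum_v\mu_v\Var\psi(\zeta_v)\le5t(2\eta+16\Lambda\eta)\le90t\Lambda\eta\le\varepsilon^2/8.
\]

\emph{Step 4: conclusion.} Let $\bZ'$ be an independent copy of $\bZ$. Using $|x-\psi(x)|\le x^2/\Lambda$ and Step 1,
\[
\E\norm{\bZ-\bZ'}_1\le\Bigl(2\sum_v\mu_v\Var\psi(\zeta_v)\Bigr)^{1/2}+\frac2\Lambda\le\varepsilon.
\]
So some $\norm\cdot_1$-ball of radius $2\varepsilon$ contains $\bZ$ with probability at least $1/2$. The corresponding values of $Z$ form a set of diameter at most $4\varepsilon\Delta_1=\Delta/N^2$. Under the original law, this set has probability at least $\frac12\exp(-d/(2N)-1-m_0L)$. By \eqref{eq:cost}, this is at least $p$ if $C_1$ is large enough.
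\end{proof}

\section{Concentration on a subspace}\label{sec:subspace}

In this section we prove Theorem~\ref{thm:subspace}. With $C_1$ as in Proposition~\ref{prop:cheap}, set
\[
c=\max\{\lceil C_1\rceil+4,\ 26\},\qquad\cL=d\log N+N^{C_1+2},\qquad\cK=C_2\cL,
\]
where $C_2$ is a large absolute constant. Implied constants may depend on $c$ but not on $C_2$. We assume that every subspace of $V_N$ of codimension $j\ge1$ has probability less than $(2e^{\cK})^{-j}$, and we derive a contradiction. This will prove the theorem.

Replace $X$ by $X/X_N$, so that distinct points of the support are nonproportional. The degenerate solutions lie in fewer than $2^N$ subspaces of codimension one, so they have probability at most $1/2$. Condition on $X$ being nondegenerate. Then
\begin{equation}\label{eq:stable}
\Prob(X\in W)\le e^{-\cK j}\qquad\text{for every }W\subseteq V_N\text{ of codimension }j\ge0.
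\end{equation}

Let $R(x)$ be the least power of 2 that is at least $\max\{1,\norm x\}$. For $k\ge0$, a \emph{$k$-partition} is a partition of the support such that, on each cell, $R$ is constant and the diameter is at most $2N^{-k}R$. Let $H_k$ be the least entropy of the cell containing $X$, over all $k$-partitions. Then $H_0=H(R(X))$, and $H_k\le H(X)<\infty$ for all $k$. We will show that $H_0$, and each increment $H_{k+1}-H_k$, is at most a small multiple of a later term of the sequence.

\subsection{A few coordinates generate the others}
\begin{lemma}\label{lem:basis}
For each $k\ge0$ one can assign to every $x$ in the support a nonempty set $B=B_k(x)\subseteq[N]$ so that
\[
\E|B_k(X)|\le8H_{k+c}/\cK
\]
and the following holds, where $\Delta=N^{-k}R(x)$. If $\Delta<N^c$, then $B=[N]$. If $\Delta\ge N^c$, then for each $i\notin B$,
\begin{equation}\label{eq:basis}
x_i=\sum_{b\in B}u_{ib}x_b,\qquad h\bigl(1:(u_{ib})_{b\in B}\bigr)\le N^{3-c}\Delta.
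\end{equation}
Moreover, $|B_0(x)|\ge2$ for all $x$, and $H_c\ge\cK/2$.
\end{lemma}

\begin{proof}
Take an optimal $(k+c)$-partition. Let $Q$ be the cell of $x$, and let $\iota(x)=\cK^{-1}\log(1/\Prob(X\in Q))$. Then $\E\iota(X)=H_{k+c}/\cK$.

Suppose that $\Delta<N^c$. Then $Q$ has diameter at most 2, and its profiles lie in an affine space of dimension at most $Nd$. By \eqref{eq:cover} and Proposition~\ref{prop:small},
\[
|Q|\le(1+8N^{10})^{Nd}N^{10N}\le N^{12N(d+1)}.
\]
Each point spans a line, of codimension $N-2\ge N/3$. For large $C_2$, \eqref{eq:stable} therefore gives $\Prob(X\in Q)\le e^{-\cK N/6}$. Thus $B=[N]$ satisfies $|B|\le6\iota(x)$.

Suppose that $\Delta\ge N^c$. Let the span of $Q$ have codimension $j$, so that $j\le\iota(x)$ by \eqref{eq:stable}. Choose a basis $x^{(1)},\dots,x^{(N-1-j)}$ of this span from $Q$. The vectors $\omega^{(l)}=x^{(l)}/x$ are linearly independent, have height at most $2N^{-c}\Delta$, and satisfy
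\[
\sum_i\omega_i^{(l)}x_i=0.
\]
Solve this linear system by Cramer's rule. This expresses the coordinates of $x$ in terms of a set $B$ of $j+1$ of them. By \eqref{eq:minors}, the coefficients have height at most $2N^{1-c}\Delta+N\log N\le N^{3-c}\Delta$, which is \eqref{eq:basis}.

In both cases $|B|\le1+6\iota(x)$. Now let $k=0$. In the first case $\iota(x)\ge N/6\ge1/2$. In the second case $j\ge1$, since otherwise \eqref{eq:basis} and \eqref{eq:norms} would give $\norm x\le2N^{4-c}R(x)<R(x)/2$. So $|B_0(x)|\ge2$ and $\iota(x)\ge1/2$ always, whence $H_c\ge\cK/2$. The sequence $H_k$ is nondecreasing, so for every $k$ we get $\E|B_k|\le1+6H_{k+c}/\cK\le8H_{k+c}/\cK$.
\end{proof}

\subsection{The cost of the scale}
\begin{lemma}\label{lem:H0}
We have $H_0=O(\cL\,\E|B_0(X)|)$.
\end{lemma}

\begin{proof}
There are $O(\log N)$ possible values $R<N^c$. Let $R=R(x)\ge N^c$ and $B=B_0(x)$. We claim that there are a set $J\subseteq[N]$ with $|J|\le|B|+1$ and a vector $a\in(K^\times)^J$ such that $ax_J$ is a nondegenerate solution and
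\begin{equation}\label{eq:short}
\norm{x_J}\ge N^{-c/2}R,\qquad\norm a\le N^{5-c/2}\norm{x_J}.
\end{equation}

For each $i\notin B$, split the nonzero terms of the relation \eqref{eq:basis} into minimal vanishing subsums. Let $J_i\subseteq B\cup\{i\}$ index the subsum containing $x_i$. It has at least two terms, and its coefficient vector has norm at most $N^{4-c}R$. If some $i$ has $\norm{x_{J_i}}\ge N^{-c/2}R$, then $J=J_i$ satisfies \eqref{eq:short}.

Otherwise, for each $i\notin B$ there is $b(i)\in B$ with $\norm{x_i/x_{b(i)}}_1<N^{-c/2}R$. Put $b(i)=i$ for $i\in B$, and define
\[
a_b=\sum_{i:\,b(i)=b}x_i/x_b\qquad(b\in B).
\]
Since $|B|\ge2$ and $x$ is nondegenerate, every $a_b$ is nonzero and $ax_B$ is a nondegenerate solution. We have $h(a)\le\log N+N^{1-c/2}R\le N^{2-c/2}R$, so $\norm a\le N^{3-c/2}R$. Also $\norm{x_B}\ge\norm x-N^{1-c/2}R\ge R/4$. So $J=B$ satisfies \eqref{eq:short}, and the claim is proved.

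Fix $J$. The profiles $\ell(x_J)$ lie in a space of dimension at most $|J|d+1$. Since $c\ge26$, \eqref{eq:short} shows that Proposition~\ref{prop:scales} applies with $f=\ell(x_J)$ and $y=ax_J$. As $\norm{x_J}\le R\le N^{c/2}\norm{x_J}$, at most $\exp(O(|J|d\log N+N^2))$ values of $R$ can occur with this $J$. Revealing $J$, or that $R<N^c$, costs entropy $O(N)$. The lemma follows from the chain rule.
\end{proof}

\subsection{The cost of one refinement}
\begin{lemma}\label{lem:refine}
For every $k\ge0$ we have $H_{k+1}-H_k=O(\cL\,\E|B_k(X)|)$.
\end{lemma}

\begin{proof}
Reveal the cell of $X$ in an optimal $k$-partition. This fixes $\Delta=N^{-k}R(X)$ and confines $X$ to a set of diameter at most $2\Delta$. Reveal $B=B_k(X)$, which costs at most $N\log2$. Let $b_0=\min B$, and put $Z_i=X_i/X_{b_0}$. Each $Z_i$ ranges over a subset of a coset of $\Gamma$ of diameter at most $2\Delta$.

For each $b\in B$, use \eqref{eq:cover} to partition the range of $Z_b$ into at most $(1+8N^c)^d$ pieces of diameter at most $N^{-c}\Delta$, and reveal the piece containing $Z_b$. This costs $O(|B|d\log N)$ in total. Let $\xi_b$ be a fixed element of the revealed piece.

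If $B\ne[N]$, then $\Delta\ge N^c$. For each $i\notin B$, \eqref{eq:basis} gives
\[
Z_i=\sum_{b\in B}u'_{ib}\xi_b,\qquad u'_{ib}=u_{ib}Z_b/\xi_b,
\]
and
\[
h\bigl(1:(u'_{ib})_{b\in B}\bigr)\le N^{3-c}\Delta+N^{1-c}\Delta\le N^{-C_1}\Delta.
\]
So Proposition~\ref{prop:cheap}, with diameter $2\Delta$, applies to the conditional law of $Z_i$. Revealing the resulting cells, which have diameter at most $2\Delta/N^2$, for all $i\notin B$ costs at most $N(d/N+N^{C_1})=O(\cL)$.

Every $Z_i$ is now confined to a set of diameter at most $2\Delta/N^2$. By \eqref{eq:norms}, $X$ is confined to a set of diameter at most $2\Delta/N$. The revealed information therefore defines a $(k+1)$-partition, and the chain rule gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subspace}]
By Lemmas~\ref{lem:basis}, \ref{lem:H0}, and~\ref{lem:refine}, there is a number $\vartheta=O(1/C_2)$ such that
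\[
H_0\le\vartheta H_c,\qquad H_{k+1}\le H_k+\vartheta H_{k+c}\quad(k\ge0).
\]
The sum $S=\sum_{k\ge0}2^{-k}H_k$ is finite, and
\[
S=H_0+\frac12\sum_{k\ge0}2^{-k}H_{k+1}\le\vartheta2^cS+\frac12S+\frac12\vartheta2^cS.
\]
Choose $C_2$ so large that $\vartheta<2^{-c}/3$. Then $S=0$, which contradicts $H_c\ge\cK/2$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

Let $K$ now be any field of characteristic zero. It suffices to bound the size of each finite set of nondegenerate solutions of \eqref{eq:unit}. Given such a set, consider the $\Q$-algebra generated by the coefficients, the coordinates of the solutions, their nonempty subsums, the nonzero differences of coordinates, and the inverses of all these. By the Nullstellensatz, it has a homomorphism to a number field. This homomorphism keeps the solutions distinct and nondegenerate, and does not increase the rank of the groups they generate. So we may assume that $K$ is a number field.

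Put $N=n+1$, and send each solution of \eqref{eq:unit} to $(a_1x_1,\dots,a_nx_n,-1)$. We obtain a finite set $F\subset V_N$ of pairwise nonproportional nondegenerate solutions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa$ be as in Theorem~\ref{thm:subspace}. We show by induction on $m$ that a set $F'\subseteq F$ whose span $U$ has dimension $m\ge1$ has at most $\kappa^{m-1}$ elements. The case $m=1$ is clear.

If $m\ge2$, then by Lemma~\ref{lem:circuits} the space $U$ has a circuit $J$ with $|J|\ge3$. Let $a$ be its coefficient vector. Apply Theorem~\ref{thm:subspace} to $aX_J$, where $X$ is uniform on $F'$. Since $x\mapsto ax_J$ maps $U$ onto $V_{|J|}$, we obtain a subspace of $U$ of some codimension $j\ge1$ that contains at least $\kappa^{-j}|F'|$ points of $F'$. By induction, $|F'|\le\kappa^j\kappa^{m-j-1}$.

Hence $|F|\le\kappa^{n-1}$, which is the stated bound after enlarging $C$. It gives $\gamma(n)=O(n\log n)$, and Theorem~\ref{thm:BSSZ} gives the matching lower bound.
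\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $F'\subseteq F$ span a space $U$ of dimension at least 2. Choose a circuit $J$ of size $k\ge3$, with coefficient vector $a$. The profiles of the solutions $y=ax_J$, $x\in F'$, lie in a space of dimension at most $r+1$. We cover these $y$ by proper subspaces of $V_k$.

The degenerate ones lie in at most $2^k$ proper subspaces. For those with $\norm y\ge2k^2\log k$, cover the unit sphere by $N^{O(r+1)}$ balls of radius $1/(2k^2)$ and apply Corollary~\ref{cor:cone} to each center. This gives $N^{O(r+1)}2^{O(N)}$ proper subspaces. The remaining $y$ are covered by $N^{O(r+1)}$ sets of diameter at most $N^{-10}$. By Proposition~\ref{prop:small}, each of these sets lies in at most $N^{10N}$ lines.

Thus $F'$ is covered by $N^{O(N+r)}$ proper subspaces of $U$. Induction on $\dim U$ gives $|F|\le N^{O(N(N+r))}$.
\end{proof}

Roots of unity have profile zero, so the same reduction and Proposition~\ref{prop:small} give the following.

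\begin{corollary}\label{cor:roots}
Equation \eqref{eq:unit} has at most $(n+1)^{10(n-1)}$ nondegenerate solutions in roots of unity.
\end{corollary}

If $n+1$ is prime, then the orderings of the nontrivial $(n+1)$st roots of unity give $n!$ nondegenerate solutions of $-x_1-\dots-x_n=1$. So the exponent has the right order.

\section{Open problems}\label{sec:open}

Theorem~\ref{thm:main} has the optimal shape when $d$ exceeds a fixed power of $n$, and Corollary~\ref{cor:roots} has it when $d=0$. We expect the same shape in between.

\begin{conjec}
There is an absolute constant $C$ such that $\cN(n,d)\le n^{Cn(d+1)}$ for all $n\ge2$ and $d\ge0$.
\end{conjec}

Our proof loses in two places here: the term $N^{C_1}$ in Proposition~\ref{prop:cheap}, and the term $N^2$ in Proposition~\ref{prop:scales}. The second comes from the exponential dependence on the dimension in Theorem~\ref{thm:EF}.

For an arbitrary subgroup of $(K^\times)^n$ of rank $r$, Theorems~\ref{thm:BSSZ} and~\ref{thm:general} place the coefficient of $r$ in the exponent between constant multiples of $\log n$ and $n\log n$. The argument of Section~\ref{sec:subspace} does not close this gap, since a single coordinate may then carry the whole rank. Finally, we do not know whether $\gamma(n)/(n\log n)$ converges.

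\end{document}
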